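\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BP}{\mathbb{P}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Calabi--Yau varieties with exactly one rational point over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every global field $K$ of characteristic $p>0$ we construct a smooth projective simply connected Calabi--Yau variety which has exactly one $K$-point. Its dimension is $2p-3$ if $p$ is odd and $3$ if $p=2$. For $p=2$ we also construct an Enriques surface with exactly one $K$-point. Thus on such varieties a rational point does not force Zariski density. The examples are not isotrivial, and for odd $p$ they are Frobenius split.
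\end{abstract}

\maketitle

\section{Introduction}
Throughout, $K$ is a global field of characteristic $p>0$, and $\bar K$ is its algebraic closure. A \emph{Calabi--Yau variety} is a smooth projective geometrically connected variety $X$ such that $\omega_X\simeq\cO_X$ and $H^i(X,\cO_X)=0$ for $0<i<\dim X$. The words ``simply connected'' and ``Frobenius split'' refer to $X_{\bar K}$. We call $X$ \emph{isotrivial} if $X_{\bar K}$ can be defined over $\bar\BF_p$.

\subsection{The goal}\label{ss:goal}
Let $X$ be a smooth projective simply connected variety over a global field, and assume that its canonical class is torsion. If $X$ has a rational point, must its rational points be Zariski dense?

For K3 surfaces over number fields this is a well known open problem, see the introduction to \cite{LMvL}. Simple connectedness excludes abelian varieties of Mordell--Weil rank zero and the varieties that map onto them. There is no purely local obstruction to density, because a smooth variety with a point over a local field has a Zariski dense set of such points.

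In this article we show that the answer is negative over \emph{every} global field $K$ of positive characteristic. We construct a simply connected Calabi--Yau variety $X$ over $K$ such that
\[
X(K)\ \text{consists of exactly one point.}
\]
It is a threefold if $p\le 3$, and it has dimension $2p-3$ if $p\ge 5$. For $p=2$ the construction also gives an Enriques surface with exactly one rational point. Moreover, given any finite separable extension $K'/K$, one can choose $X$ so that it acquires no new points over $K'$. The precise statements are in \S\ref{ss:theorems}.

Our method uses $p$-torsion in the Picard group. It says nothing about K3 surfaces, and it cannot work over number fields (see \S\ref{sss:char0}).

\subsection{The idea}
Our $X$ carries a $\mu_p$-torsor $Y\to X$ with singular total space. Each $K$-point of $X$ has a class in $K^\times/K^{\times p}$, and by the Chevalley--Weil argument only finitely many classes occur. A condition at one place of $K$ excludes all nontrivial classes, so every $K$-point of $X$ lifts to $Y$. At a second place we arrange that $Y$ has only one local point, namely a singular point whose tangent cone is anisotropic. Since $Y\to X$ is inseparable, this is compatible with smoothness of $X$.

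\subsection{Earlier work}
Rational points on Enriques surfaces over number fields are potentially dense \cite{BT}. On certain diagonal quartic surfaces over $\mathbb{Q}$, one rational point outside an explicit union of curves forces density \cite{LMvL}.

In characteristic $p$, inseparability is known to force finiteness of the set of rational points on certain wound unipotent groups \cite{Oe} and on regular curves that change genus \cite{Vo}. The former are not proper, and the latter are not smooth. For smooth projective varieties, the closest results that we know concern the Brauer--Manin set. Lazda and Skorobogatov \cite{LS}, extending a theorem of Valloni on supersingular K3 surfaces, prove that almost all places are potentially relevant to the Brauer--Manin obstruction as soon as the Picard scheme has $p$-torsion or the unipotent Brauer group is nonzero; see also \cite{BV}. Valloni \cite{Va} constructs a K3 surface in characteristic $2$ whose rational points are not dense in the Brauer--Manin set; they are, however, Zariski dense.

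Producing smooth varieties as quotients of singular complete intersections by a free action of $\mu_p$ is an old idea, see \cite{BM,La}.

\subsection{Structure of the article}
In \S\ref{s:recollections} we recall some facts about $\mu_p$-torsors. In \S\ref{s:definition} we define a linear system of varieties $X_F$ and formulate two theorems. The first one describes the geometry of a general $X_F$ and is proved in \S\ref{s:geometry}. The second one says that some of these $X_F$ have a single rational point. It is deduced in \S\ref{s:global} from two local statements, which are proved in \S\ref{s:local}.

\section{Recollections on $\mu_p$-torsors}\label{s:recollections}
\subsection{Quotients by $\mu_p$}\label{ss:quotients}
The material of this subsection is standard, see e.g.\ \cite{RS}.

\subsubsection{The quotient}
Let $Z$ be a smooth projective variety of dimension $n+1$ over a field of characteristic $p$. An action of $\mu_p$ on $Z$ is the same as a vector field $D$ with $D^p=D$. The quotient $Q:=Z/\mu_p$ is a projective variety with the same underlying space as $Z$ and with structure sheaf $\ker D\subset\cO_Z$. Its formation commutes with field extensions. The morphism $\pi:Z\to Q$ is a finite universal homeomorphism.

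If $H$ is a line bundle on $Z$, then the $p$-th powers of its transition functions define a line bundle $M$ on $Q$ with $\pi^*M=H^{\otimes p}$. The sections of $H^{\otimes p}$ that come from $M$ are called \emph{invariant}. The $p$-th power of any section of $H$ is invariant.

\subsubsection{The free locus}\label{sss:free}
Let $Z^\circ\subset Z$ be the locus where $D\ne0$, and let $Q^\circ:=\pi(Z^\circ)$. Zariski-locally on $Z^\circ$ there is an invertible function $f$ with $Df=f$. It identifies $Z^\circ\to Q^\circ$ with the $\mu_p$-torsor of $p$-th roots of $f^p\in\cO_Q^\times$.

At a geometric point $z\in Z^\circ$ there are formal coordinates $\xi,\eta_1,\dots,\eta_n$ such that $D$ is a unit multiple of $\partial/\partial\xi$. Then
\begin{equation}\label{e:coordinates}
\hat\cO_{Q,\pi(z)}=k[[\xi^p,\eta_1,\dots,\eta_n]],
\end{equation}
where $k$ is the residue field. In particular, $Q^\circ$ is smooth.

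\subsection{The class of a point}
\subsubsection{Definition}
For an extension $k$ of the ground field and $q\in Q^\circ(k)$, let
\[
\tau(q)\in H^1(k,\mu_p)=k^\times/k^{\times p}
\]
be the class of the torsor $\pi^{-1}(q)$. It is represented by $f^p(q)$, where $f$ is as in \S\ref{sss:free}. One has $\tau(q)=1$ if and only if $q$ lifts to $Z(k)$. Triviality of $\tau(q)$ can be checked over a finite separable extension of $k$.

\begin{lem}\label{l:classes}
Let $K'$ be a global field of characteristic $p$, let $w$ be a place of $K'$, and let $S$ be a finite set of places.

(i) The map $K'^\times/K'^{\times p}\to K_w'^\times/K_w'^{\times p}$ is injective.

(ii) The subgroup $T_S\subset K'^\times/K'^{\times p}$ of classes whose valuation at each place outside $S$ is divisible by $p$ is finite.

(iii) Suppose that $(Z,D)$ is defined over $K'_w$. For any finite subset $\Sigma\subset K_w'^\times/K_w'^{\times p}$, the set of $q\in Q^\circ(K'_w)$ with $\tau(q)\notin\Sigma$ is open in $Q(K'_w)$.
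\end{lem}

\begin{proof}
Both in $K'$ and in $K'_w$, an element $a\ne0$ is a $p$-th power if and only if $da/a=0$. This gives (i). If $a$ represents an element of $T_S$, then $da/a$ has at most simple poles, all of them in $S$. Such forms constitute a finite-dimensional vector space over a finite field, whence (ii). Finally, $K_w'^{\times p}$ is closed in $K_w'^\times$, and $\tau$ is locally represented by the continuous function $f^p$. This gives (iii).
\end{proof}

\subsubsection{Remark}\label{sss:char0}
The subgroup $K_w'^{\times p}$ is not open, and the function $\tau$ need not be locally constant. We will see that its fibers can have isolated points. Over a local field of characteristic $0$, by contrast, the class of the fiber of a torsor under a finite group scheme is locally constant.

\section{Definition of the varieties $X_F$}\label{s:definition}
\subsection{Auxiliary data}
\subsubsection{The two cases}
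We work in one of the following situations:
\begin{enumerate}
\item[(a)] $p$ is odd, $r:=2$, and $e:=p$;
\item[(b)] $p=2$, $r\in\{3,4\}$, and $e:=2(r-2)$.
\end{enumerate}
In both cases $e\ge p$. We put $n:=r(p-1)-1$.

\subsubsection{Two places and two extensions}\label{sss:extensions}
Fix a finite separable extension $K'/K$. Choose distinct places $v,w$ of $K$ that split completely in $K'$, and choose $K$-embeddings of $K'$ into $K_v$ and $K_w$.

We say that an extension of $K$ is \emph{inert} at a place if its tensor product with the completion is an unramified field extension. Choose a cyclic extension $E/K$ of degree $p$, with a generator $\sigma$ of its Galois group. In case (b), choose also a separable extension $L/K$ of degree $r$. We impose the following conditions:
\begin{enumerate}
\item[(a)] $E$ is inert at $v$ and at $w$;
\item[(b)] $E$ is split at $v$ and inert at $w$, while $L$ is inert at $v$ and split completely at $w$.
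\end{enumerate}
Such extensions exist by weak approximation and Krasner's lemma (for $E$, approximate Artin--Schreier equations).

\subsection{The ambient variety}
\subsubsection{The projective space $\Pi$}
Let $\Pi\simeq\BP^{p-1}_K$ be the space of lines in the $K$-vector space $E$, and let $\one\in\Pi(K)$ be the line spanned by $1$. Over $E$, the maps $\sigma^i$ give homogeneous coordinates $x_i$, $i\in\BZ/p\BZ$. In these coordinates $\one=(1:\dots:1)$, and the norm form of $E/K$ is $\Nm=\prod_i x_i$.

Consider the vector field $\delta:=\sum_i i\,x_i\,\partial/\partial x_i$. The Galois group shifts the indices, and a shift changes this expression by a multiple of the Euler field. So $\delta$ is a vector field on $\Pi$ defined over $K$. It satisfies $\delta^p=\delta$. Its zeros are the $p$ coordinate points, which we call the \emph{fixed} points. Note that $\one$ is not fixed.

\subsubsection{The variety $Z$}
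In case (a) let $Z:=\Pi\times\Pi$ and $D:=(\delta,-\delta)$. We denote the coordinates on the two factors by $x_i$ and $y_i$, and we give them \emph{weights} $i$ and $-i$, respectively.

In case (b) let $Z$ be the Weil restriction of $\Pi_L$ from $L$ to $K$. This is the form of $\Pi^r$ in which the Galois group permutes the factors as it permutes the embeddings of $L$. The vector field $(\delta,\dots,\delta)$ descends to a vector field $D$ on $Z$. On each factor we give $x_i$ the weight $i$.

In both cases $Z_{\bar K}=(\BP^{p-1})^r$, so $\dim Z=n+1$. The bundle $\cO(1,\dots,1)$ descends to a very ample line bundle $H$ on $Z$, and $H^{\otimes p}$ is anticanonical. We have the point
\[
P:=(\one,\dots,\one)\in Z^\circ(K).
\]
We use the notation $Q$, $M$, $\pi$ of \S\ref{ss:quotients}, and we put $\Phi:=Z\setminus Z^\circ$. Over $\bar K$, the set $\Phi$ consists of the $p^r$ coordinate points. The invariant sections of $H^{\otimes p}$ over $\bar K$ are spanned by the monomials of multidegree $(p,\dots,p)$ and of total weight $0\in\BZ/p\BZ$.

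\subsection{The linear system}
We introduce the following $K$-vector spaces:
\begin{itemize}
\item $V$ is the space of sections of $H$ vanishing at $P$;
\item $W$ is the space of invariant sections of $H^{\otimes p}$ vanishing at $P\in Z$ to order at least $e$;
\item $W_0\subset W$ is the subspace of sections vanishing on $\Phi$;
\item $\Lambda\subset H^0(Q,M)$ is the span of $W$ and of the sections $\ell^p$, $\ell\in V$.
\end{itemize}
We also regard them as affine spaces over $K$. The morphism
\begin{equation}\label{e:parametrization}
V\times W\to\Lambda,\qquad (\ell,G)\mapsto \ell^p+G
\end{equation}
is surjective on $\bar K$-points.

For $F\in\Lambda$ let $X_F\subset Q$ and $Y_F\subset Z$ be the zero schemes of $F$. Then $\pi(P)\in X_F(K)$. If $F$ has no zeros on $\Phi$, then $Y_F\to X_F$ is a $\mu_p$-torsor.

\subsection{Formulation of the theorems}\label{ss:theorems}
\begin{thm}\label{t:geometry}
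There is a nonempty Zariski open subset $U\subset\Lambda$ such that for every $F\in U(K)$ the following statements hold.

(i) $F$ has no zeros on $\Phi$, and $X_F$ is a smooth projective geometrically connected variety of dimension $n$. It is simply connected and not isotrivial.

(ii) If $p$ is odd, then $X_F$ is a Frobenius split Calabi--Yau variety of dimension $2p-3$.

(iii) If $p=2$, then $X_F$ is a classical Enriques surface for $r=3$ and a Calabi--Yau threefold for $r=4$.
\end{thm}

\begin{thm}\label{t:arithmetic}
There exists $F\in U(K)$ such that $X_F(K')=\{\pi(P)\}$.
\end{thm}

Theorem~\ref{t:geometry} is proved in \S\ref{s:geometry}, and Theorem~\ref{t:arithmetic} in \S\ref{s:global}. Together they give the result announced in \S\ref{ss:goal}.

\begin{cor}
Let $K'/K$ be a finite separable extension of global fields of characteristic $p$. There is a simply connected non-isotrivial Calabi--Yau variety $X$ over $K$ of dimension $\max(3,2p-3)$ such that $X(K)=X(K')$ is a single point. If $p=2$, there is also a simply connected non-isotrivial Enriques surface with this property. \qed
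\end{cor}

\section{Proof of Theorem~\ref{t:geometry}}\label{s:geometry}
In this section we work over $\bar K$ and omit it from the notation. We will impose finitely many nonempty open conditions on $F\in\Lambda_{\bar K}$. The set $U$ is the intersection of the corresponding open subsets and of their Galois conjugates.

\subsection{Smoothness}
For general $\ell\in V$ the section $\ell^p$ has no zeros on $\Phi$. Moreover, the derivative of $\ell$ at $P$ along $D$ is nonzero, so by \eqref{e:coordinates} the divisor $X_{\ell^p}$ is smooth at $\pi(P)$. Both properties therefore hold for a general $F\in\Lambda$. It remains to study $X_F$ at the points $\pi(z)$ with $z\in Z^\circ\setminus\{P\}$.

\subsubsection{The number $\rho(z)$}
Choose a local trivialization of $H$, and use its $p$-th power to trivialize $H^{\otimes p}$. Then each $F\in\Lambda$ has a differential $d_zF\in T^*_zZ$. Changing the trivialization multiplies all these differentials by the same nonzero scalar. Let $\rho(z)$ be the dimension of their span.

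We will use the following observation. If $z=(z_1,\dots,z_r)\in Z^\circ\setminus\{P\}$, then
\begin{equation}\label{e:indices}
\text{there exist $i\ne j$ such that $z_i$ is not fixed and $z_j\ne\one$.}
\end{equation}
Indeed, the sets $\{i\mid z_i\text{ is not fixed}\}$ and $\{j\mid z_j\ne\one\}$ are nonempty, and their union is $\{1,\dots,r\}$, where $r\ge2$.

\begin{lem}\label{l:codimension}
Let $z\in Z^\circ\setminus\{P\}$ and $q:=\pi(z)$. The sections $F\in\Lambda$ vanishing at $q\in Q$ to order at least $2$ form a subspace of codimension $\rho(z)+2$.
\end{lem}

\begin{proof}
Take $i,j$ as in \eqref{e:indices}. The space $V$ contains every product of $r$ linear forms, one on each factor, in which the $j$-th form vanishes at $\one$. By varying the $i$-th form, we find $\ell_0,\ell_1\in V$ with
\[
\ell_0(z)\ne0,\qquad \ell_1(z)=0,\qquad D(\ell_1/\ell_0)(z)\ne0.
\]
By \eqref{e:coordinates}, $\cO_{Q,q}/\fm_q^2$ has basis $1,\xi^p,\eta_1,\dots,\eta_n$. Consider the map $\Lambda\to\cO_{Q,q}/\fm_q^2$ given by $F\mapsto F/\ell_0^p$. It takes $\ell_0^p$ to $1$ and $\ell_1^p$ to a nonzero multiple of $\xi^p$. These two elements span the kernel of $d_z:\cO_{Q,q}/\fm_q^2\to T_z^*Z$. So the map has rank $\rho(z)+2$.
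\end{proof}

\begin{lem}\label{l:strata}
For every $s\ge0$, the locus in $Z^\circ\setminus\{P\}$ where $\rho=s$ has dimension at most $s+1$.
\end{lem}

\begin{proof}
\emph{Case (a).} Let $z=(x,y)$, and suppose that $x$ is not fixed and $y\ne\one$. Choose a linear form $\lambda$ with $\lambda(\one)=0$ and $\lambda(y)\neq0$. Choose $a\ne b$ such that $x_a$ and $x_b$ do not vanish at $x$. For each $c\ne a,b$ there is an $i\in\{0,\dots,p-1\}$ such that the monomial $A_c:=x_cx_a^ix_b^{p-1-i}$ has weight $0$. Then $A_c(x)\lambda(y)^p\in W$. In the chart $x_b=1$ we have $A_c=x_cx_a^i$, so the differentials of these $p-2$ sections at $z$ are linearly independent. They come from the first factor and annihilate $(\delta,0)$. The same holds with the factors interchanged.

By \eqref{e:indices}, it follows that $\rho\ge p-2$ everywhere. Let $Z_1$ be the open set where neither component is fixed or equal to $\one$. Its complement has dimension $p-1$, so the required bound holds outside $Z_1$.

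On $Z_1$ we have found $2p-4$ independent differentials, all of which annihilate $(\delta,0)$. Put $m_i:=x_iy_i-x_0y_0$. Then $m_1^{p-1}m_2\in W$, and the derivative of the function $m_1^{p-1}m_2/m_1^p$ along $(\delta,0)$ equals
\[
(2x_2y_2m_1-x_1y_1m_2)/m_1^2\ne0 .
\]
So $\rho\ge 2p-3$ on a dense open subset of $Z_1$, and $\rho\ge2p-4$ on all of $Z_1$. Since $\dim Z_1=2p-2$, the bound holds on $Z_1$ as well.

\emph{Case (b).} Let $a_i$ and $b_i$ be the forms $x_0x_1$ and $(x_0+x_1)^2$ on the $i$-th factor. The form $a_i$ has weight $1$ and vanishes exactly at the fixed points; its differential vanishes nowhere. The form $b_i$ has weight $0$, vanishes only at $\one$, and has zero differential. For $i\ne j$ put
\begin{equation}\label{e:fij}
f_{ij}:=a_ia_j\prod_{k\ne i,j}b_k\in W_0 .
\end{equation}
Let $I:=\{k\mid z_k=\one\}$. The points with a given $I$ form a locus of dimension $r-|I|$, so it suffices to show that $\rho(z)\ge r-|I|-1$.

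If $|I|\le1$, choose $i$ such that $z_i$ is not fixed and $I\subset\{i\}$. For $j\ne i$, the covector $d_zf_{ij}$ has nonzero $j$-th component, and its $k$-th component is zero for $k\ne i,j$. Hence $\rho(z)\ge r-1$. If $I=\{i,j\}$ has two elements, then $d_zf_{ij}\ne0$, so $\rho(z)\ge1\ge r-3$. If $|I|\ge3$, there is nothing to prove.
\end{proof}

\subsubsection{Conclusion}
By Lemmas~\ref{l:codimension} and \ref{l:strata}, the set of pairs $(z,F)\in(Z^\circ\setminus\{P\})\times\Lambda$ such that $F$ vanishes at $\pi(z)$ to order at least $2$ has dimension less than $\dim\Lambda$. So $X_F$ is smooth of dimension $n$ for general $F$.

In the rest of this section we assume that $F$ has no zeros on $\Phi$ and that $X:=X_F$ is smooth. We put $Y:=Y_F$.

\subsection{Cohomology and the canonical class}
\subsubsection{The groups $H^i(X,\cO_X)$}\label{sss:cohomology}
We have a $\mu_p$-equivariant exact sequence
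\[
0\to H^{\otimes(-p)}\xrightarrow{\,F\,}\cO_Z\to\cO_Y\to0 .
\]
It shows that $H^0(Y,\cO_Y)=\bar K$, that $H^i(Y,\cO_Y)=0$ for $0<i<n$, and that
\[
H^n(Y,\cO_Y)=H^{n+1}(Z,H^{\otimes(-p)}).
\]
The last space is spanned by the \v Cech class of $\Delta^{-1}$, where $\Delta$ is the product of all $rp$ coordinates. The weight of $\Delta$ is $0$ in case (a) and $r \bmod 2$ in case (b).

The space $H^i(X,\cO_X)$ is the weight $0$ part of $H^i(Y,\cO_Y)$. So $X$ is connected, and $H^i(X,\cO_X)=0$ for $0<i<n$. Moreover, $H^n(X,\cO_X)$ is zero if $(p,r)=(2,3)$ and one-dimensional otherwise.

\subsubsection{The canonical class}
By adjunction, the dualizing sheaf of $Y$ is trivial. Being a $\mu_p$-torsor, $Y$ is a principal divisor in the total space of a $p$-torsion line bundle on $X$, so $\omega_{Y/X}$ is torsion. Hence $\pi^*\omega_X$ is torsion, and $\omega_X$ is numerically trivial.

If $(p,r)\ne(2,3)$, then $\omega_X$ has a nonzero section by Serre duality, so it is trivial. Thus $X$ is a Calabi--Yau variety. If $(p,r)=(2,3)$, then $X$ is a surface with numerically trivial canonical class and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, i.e., a classical Enriques surface \cite{BM}.

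\subsubsection{The fundamental group}
By Grothendieck's Lefschetz theorem \cite[Exp.~XII, Cor.~3.5]{SGA2}, an effective ample divisor in a smooth connected projective variety of dimension at least $3$ has the same fundamental group as the variety. So $Y$ is simply connected. Since $Y\to X$ is a universal homeomorphism, so is $X$.

\subsubsection{Frobenius splitting in case (a)}
Since $\omega_X$ is trivial, $X$ is Frobenius split if Frobenius acts nontrivially on $H^n(X,\cO_X)$, see \cite{MR}. By \S\ref{sss:cohomology}, the latter means that the coefficient of $\Delta^{p-1}$ in $F^{p-1}$ is nonzero. This is an open condition on $F\in\Lambda$. To see that it is nonempty, consider
\[
F:=(x_0y_1-x_{-1}y_0)(x_1y_0-x_0y_{-1})\prod_{i=2}^{p-1}(x_iy_i-x_0y_0)\in W .
\]
Give $x_0,y_0$ degree $0$, give $x_1,y_1$ degree $2$, and give the other variables degree $1$. The part of $F$ of highest degree is $\Delta$, so the part of $F^{p-1}$ of highest degree is $\Delta^{p-1}$.

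\subsection{Non-isotriviality}
\subsubsection{An invariant}
For $\alpha,\beta\in\{0,1\}$, take the $\alpha$-th coordinate on the first factor, the $\beta$-th coordinate on the second one, and the $0$-th coordinate on each remaining factor. Let $c_{\alpha\beta}$ be the coefficient in $F$ of the $p$-th power of their product. It is nonzero because $F$ has no zeros on $\Phi$. The ratio
\[
j(F):=\frac{c_{00}\,c_{11}}{c_{01}\,c_{10}}
\]
does not change if we rescale the coordinates or $F$. Considering the sections $\ell^p$, $\ell\in V$, we see that $j$ is not constant on $\Lambda$.

The coordinates are defined over a finite extension $K_1$ of $K$. Let $\kappa$ be the field of constants of $K_1$; it is finite. We impose the open condition $j(F)\notin\kappa$. If $F$ is defined over $K$, this condition implies that $j(F)\notin\bar\BF_p$. So the next lemma completes the proof of Theorem~\ref{t:geometry}.

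\begin{lem}
If $X\simeq X_0\otimes_{\bar\BF_p}\bar K$ for some variety $X_0$, then $j(F)\in\bar\BF_p$.
\end{lem}

\begin{proof}
Since $H^1(X,\cO_X)=0$, every line bundle on $X$ comes from $X_0$. A $\mu_p$-torsor over $X$ is determined up to isomorphism by the associated $p$-torsion line bundle, so $Y\to X$ comes from a torsor $Y_0\to X_0$.

Let $H_i$ be the pullback of $\cO(1)$ from the $i$-th factor of $Z$, linearized by the weights of the coordinates. The equivariant bundle $H_i|_Y$ descends to $X$, so it comes from an equivariant bundle on $Y_0$. The bundle $H_i\otimes H^{\otimes(-p)}$ has no cohomology, so $H^0(Y,H_i)=H^0(Z,H_i)$. The weight spaces of this representation are the lines spanned by the coordinates, and they are defined over $\bar\BF_p$. Thus after rescaling the coordinates, the embedding $Y\hookrightarrow(\BP^{p-1})^r$ is defined over $\bar\BF_p$. Then $F$ is proportional to a form with coefficients in $\bar\BF_p$.
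\end{proof}

\section{Two local statements}\label{s:local}
\subsection{At the place $v$: an isolated point of $Y_F$}
\begin{prop}\label{p:v}
There is a nonempty open subset $\Omega_v\subset(V\times W)(K_v)$ such that for every $(\ell,G)\in\Omega_v$, the only zero of $\ell^p+G$ in $Z(K_v)$ is $P$.
\end{prop}

The proof is given in \S\ref{sss:proof v}. Note that a nonzero value of a section of $H^{\otimes p}$ at a $K_v$-point has a well-defined valuation modulo $p$, which is $0$ for sections of the form $\ell^p$.

\begin{lem}\label{l:model}
There exist $\ell_0\in V(K_v)$ and $G_0\in W(K_v)$ with the following properties:

(i) all nonzero values of $G_0$ on $Z(K_v)$ have valuation prime to $p$;

(ii) $P$ is the only common zero of $\ell_0$ and $G_0$ in $Z(K_v)$;

(iii) if $g$ is the term of degree $e$ in the Taylor expansion of $G_0$ at $P$, then $g$ and $d_P\ell_0$ have no common zero in $T_PZ\otimes K_v$ other than $0$.
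\end{lem}

\begin{proof}
Let $\varpi\in K_v$ be a uniformizer.

\emph{Case (a).} The field $E_v:=E\otimes_KK_v$ is unramified of degree $p$ over $K_v$, and a point of $Z(K_v)$ is represented by a pair $(x,y)\in E_v^\times\times E_v^\times$. Put $\nu(z):=\Nm(\sigma z-z)$. For $z\in E_v$ we have $\nu(z)=0$ if and only if $z\in K_v$; otherwise the valuation of $\nu(z)$ is divisible by $p$. Define
\[
G_0(x,y):=\varpi\,\nu(xy)+\varpi^2\,\nu(x\cdot\sigma y).
\]
In coordinates,
\[
\nu(xy)=\prod_i(x_{i+1}y_{i+1}-x_iy_i),\qquad
\nu(x\cdot\sigma y)=\prod_i(x_{i+1}y_{i+2}-x_iy_{i+1}).
\]
Each of these is a product of $p$ forms that have equal weights and vanish at $P$. So $G_0\in W(K_v)$.

When nonzero, the two summands of $G_0$ have valuations $1$ and $2$ modulo $p$. Since $p\geq 3$, this proves (i). It also shows that $G_0(x,y)=0$ only if $xy$ and $x\cdot\sigma y$ are both in $K_v$. In that case $c:=\sigma y/y$ is in $K_v$, and $c^p=\Nm(c)=1$. So $c=1$, whence $y\in K_v$ and $x\in K_v$. Thus (ii) holds for any $\ell_0$.

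Writing $x=1+\alpha$ and $y=1+\beta$, we identify $T_PZ\otimes K_v$ with $(E_v/K_v)^2$. Then
\[
g(\alpha,\beta)=\varpi\,\nu(\alpha+\beta)+\varpi^2\,\nu(\alpha+\sigma\beta).
\]
This vanishes if and only if $\alpha=-\beta$ and $\sigma\beta=\beta$ in $E_v/K_v$. By the normal basis theorem, $\sigma$ acts on $E_v$ by a single Jordan block, so these conditions define a line. As $H$ is very ample, we can choose $\ell_0\in V(K_v)$ whose differential is nonzero on this line. This gives (iii).

\emph{Case (b).} Since $E$ splits at $v$, the function $s:=x_1/x_0$ identifies $\Pi_{K_v}$ with $\BP^1$. So $Z(K_v)=\BP^1(L_v)$, where $L_v:=L\otimes_KK_v$ is a field. Over a separable closure of $K_v$ we have affine coordinates $s_1,\dots,s_r$ on $Z$, each of weight $1$. The sections of $H$ are the polynomials of degree at most $1$ in each $s_i$.

Let $R$ be the span of the differences $s_i-s_j$ if $r=3$, and the span of the products $(s_i-s_j)(s_k-s_l)$ with $i,j,k,l$ distinct if $r=4$. The space $R$ is two-dimensional and stable under permutations of the variables, so it has a basis $m_1,m_2$ of sections defined over $K_v$. The elements of $R$ have the same weight, and they are homogeneous of degree $r-2$ in the variables $s_i-1$. Let $\psi$ be the norm form of the unramified quadratic extension of $K_v$, viewed as a binary quadratic form. Then
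\[
G_0:=\varpi\,\psi(m_1,m_2)
\]
belongs to $W(K_v)$ and satisfies (i).

Suppose that $G_0$ vanishes at $s\in L_v$. Then all elements of $R$ vanish there, so at least three of the $r$ conjugates of $s$ are equal. Since $L_v$ is a field, all distinct conjugates occur with the same multiplicity. As $r\le4$, we get $s\in K_v$. So the zeros of $G_0$ in $\BP^1(L_v)$ lie on the diagonal $\BP^1(K_v)$. Identifying $T_PZ\otimes K_v$ with $L_v$, we have $g(t)=G_0(1+t)$, so the zeros of $g$ lie on the tangent line to the diagonal.

The restriction map from $H^0(Z_{K_v},H)$ to the sections of $\cO(r)$ on the diagonal is surjective. Choose $\ell_0$ restricting to $(s-1)h(s)$, where $h\in K_v[s]$ is irreducible of degree $r-1\ge2$. This restriction has a simple zero at $s=1$ and no other zero in $\BP^1(K_v)$. So $\ell_0\in V(K_v)$, and (ii), (iii) hold.
\end{proof}

\subsubsection{Proof of Proposition~\ref{p:v}}\label{sss:proof v}
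We show that a small neighborhood of $(\ell_0,G_0)$ will do. Trivialize $H$ near $P$, choose analytic coordinates $t$ on $Z(K_v)$ centered at $P$, and let $|t|$ be the maximum norm.

By property (iii) and compactness of the unit sphere, there is a constant $c\in(0,1]$ such that for every $t\neq0$, either $|d_P\ell_0(t)|\ge c|t|$ or $|g(t)|\ge c|t|^e$. Hence there is a ball $B$ around $P$, of radius at most $1$, such that for all $\ell\in V(K_v)$ close to $\ell_0$ and all $t\in B$ we have
\[
|\ell(t)|\ge c|t|\qquad\text{or}\qquad|G_0(t)|\ge c|t|^e .
\]
By property (i) and the inequality $e\ge p$, this gives
\[
|\ell(t)^p+G_0(t)|=\max\bigl(|\ell(t)|^p,|G_0(t)|\bigr)\ge c^p|t|^e .
\]
All elements of the finite-dimensional space $W(K_v)$ vanish at $P$ to order at least $e$. So if $G\in W(K_v)$ is close to $G_0$, then $|G(t)-G_0(t)|<c^p|t|^e$ for all nonzero $t\in B$. Therefore $\ell^p+G$ has no zeros in $B\setminus\{P\}$.

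By (i) and (ii), the section $\ell_0^p+G_0$ has no zeros on the compact set $Z(K_v)\setminus B$. The same is then true for all nearby sections. \qed

\subsection{At the place $w$: a divisor whose points have trivial class}
\begin{prop}\label{p:w}
There exists $N\in W_0(K_w)$ such that every zero $q\in Q(K_w)$ of $N$ lies in $Q^\circ$ and satisfies $\tau(q)=1$.
\end{prop}

\begin{proof}
In both cases $Z_{K_w}=\Pi_{K_w}^r$, and $E_w:=E\otimes_KK_w$ is a field. Let $\lambda:=\sum_ix_i$ be the trace form of $E/K$; it vanishes at $\one$. In case (a) put $N:=\lambda(x)^p\Nm(y)$. This section lies in $W_0$ because $\Nm$ has weight $0$ for odd $p$. In case (b) put $N:=f_{12}$, see \eqref{e:fij}. Thus in both cases $N$ is a product of $r$ forms, one on each factor, each of which is either $\Nm$ or $\lambda^p$.

Let $q\in Q(K_w)$ be a zero of $N$. Since $\pi$ is a universal homeomorphism, $q$ lifts to a point $z=(z_1,\dots,z_r)$ of $Z$ over the perfect closure $k$ of $K_w$. The algebra $E\otimes_Kk$ is a field, so $\Nm(z_i)\ne0$ for every $i$. In other words, all coordinates of all the $z_i$ are nonzero. It follows that $z\in Z^\circ$ and that $\lambda(z_i)=0$ for some $i$.

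For $0\le j<p$, let $c_j\neq0$ be the value of $x_j/x_0$ at this $z_i$. Consider the functions $(x_1/x_0)^p$ and $(x_j/x_0)(x_1/x_0)^{-j}$ on the $i$-th factor. They are invariant, regular at $z$, and defined over $E_w$. So they descend to $Q_{E_w}$, and their values at $z$ are in $E_w$:
\[
c_1^p\in E_w^\times,\qquad c_j\in E_w^\times\cdot c_1^j .
\]
The equation $\lambda(z_i)=0$ says that $\sum_jc_j=0$. Thus $c_1$ is a root of a nonzero polynomial of degree less than $p$ over $E_w$. Since $c_1^p\in E_w$, this forces $c_1\in E_w$.

Over $E_w$ we can take $(x_1/x_0)^{\pm1}$ as the function $f$ from \S\ref{sss:free}. So the image of $\tau(q)$ in $E_w^\times/E_w^{\times p}$ is the class of $c_1^{\pm p}$, which is trivial. As $E_w/K_w$ is separable, $\tau(q)=1$.
\end{proof}

\section{Proof of Theorem~\ref{t:arithmetic}}\label{s:global}
\subsection{Plan}
We want $F$ to be as in Proposition~\ref{p:v} at the place $v$, and to be very close to a multiple of $N$ at the place $w$. The required closeness depends on the finite group of classes that have to be excluded, and this group depends on $F$. To avoid circularity, we first fix the values of $F$ on $\Phi$, which is enough to bound the group. After that we change $F$ only by elements of $W_0$.

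\subsection{The first approximation}
The preimage of $U$ under \eqref{e:parametrization} is a nonempty Zariski open subset of the affine space $V\times W$. So we can choose $(\ell,G)\in(V\times W)(K)\cap\Omega_v$ such that
\[
F_1:=\ell^p+G\in U(K).
\]
Let $G_1,\dots,G_d$ be a basis of $W_0$.

\subsubsection{An integral model}
Let $S$ be a finite set of places of $K$ containing $v$, $w$, and at least one more place. Let $A\subset K$ be the ring of $S$-integers. Enlarging $S$, we may assume the following:
\begin{itemize}
\item $Q$ extends to a projective $A$-scheme $\cQ$, and $M$ extends to a line bundle on $\cQ$;
\item the torsor $Z^\circ\to Q^\circ$ extends to $\cQ\setminus\bar\Phi$, where $\bar\Phi$ is the closure of $\pi(\Phi)$;
\item $F_1,G_1,\dots,G_d$ extend to sections over $\cQ$, and $F_1$ has no zeros on $\bar\Phi$.
\end{itemize}
The sections $G_i$ vanish on $\bar\Phi$. Let $\Gamma\subset W_0$ be their $A$-span. Let $T\subset K'^\times/K'^{\times p}$ be the finite group from Lemma~\ref{l:classes}(ii) for the set of places of $K'$ above $S$.

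\begin{lem}\label{l:selmer}
If $F\in F_1+\Gamma$ and $q\in X_F(K')$, then $\tau(q)\in T$.
\end{lem}

\begin{proof}
The zero scheme of $F$ in $\cQ$ is proper over $A$ and disjoint from $\bar\Phi$. So $q$ extends to a morphism $\Spec A'\to\cQ\setminus\bar\Phi$, where $A'$ is the integral closure of $A$ in $K'$. Hence $\tau(q)$ comes from a $\mu_p$-torsor over $A'$. Over each local ring of $A'$, such a torsor consists of the $p$-th roots of a unit.
\end{proof}

\subsection{The second approximation}
\subsubsection{The condition at $w$}
By Lemma~\ref{l:classes}(i), we may regard $T$ as a subgroup of $K_w^\times/K_w^{\times p}$. By Lemma~\ref{l:classes}(iii), the set
\[
O:=\{q\in Q^\circ(K_w)\mid\tau(q)\notin T\setminus\{1\}\}
\]
is open in $Q(K_w)$. Its complement is compact, and by Proposition~\ref{p:w} the section $N$ has no zeros on this complement. So there is an open neighborhood $\Omega_w$ of $N$ in $H^0(Q,M)\otimes K_w$ consisting of sections all of whose zeros in $Q(K_w)$ lie in $O$.

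Choose $a\in K_w^\times$ so large that $N+a^{-1}F_1\in\Omega_w$. The condition
\begin{equation}\label{e:w}
a^{-1}(F_1+G')\in\Omega_w
\end{equation}
on $G'\in W_0(K_w)$ is open, and it holds for $G'=aN$.

\subsubsection{The condition at $v$}
The conditions
\begin{equation}\label{e:v}
(\ell,G+G')\in\Omega_v,\qquad F_1+G'\in U(K_v)
\end{equation}
on $G'\in W_0(K_v)$ are open, and they hold for $G'=0$.

\subsubsection{End of the proof}
Since $S$ contains a place other than $v$ and $w$, strong approximation shows that $A$ is dense in $K_v\times K_w$. So there exists $G'\in\Gamma$ satisfying both \eqref{e:w} and \eqref{e:v}. Put $F:=F_1+G'\in U(K)$.

Let $q\in X_F(K')$. By Lemma~\ref{l:selmer}, we have $\tau(q)\in T$. By \eqref{e:w}, the image of $q$ in $Q(K_w)$ lies in $O$. Hence $\tau(q)=1$, and $q=\pi(z)$ for some $z\in Z(K')\subset Z(K_v)$. The point $z$ is a zero of $F=\ell^p+(G+G')$. By \eqref{e:v} and Proposition~\ref{p:v}, we get $z=P$. \qed

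\end{document}
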